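\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\Ph}{\widehat{\mathbf{P}}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\lr}{\leftrightarrow}
\newcommand{\nlr}{\nleftrightarrow}
\newcommand{\one}{\mathbf{1}}

\begin{document}
\title[The two largest components on a finite transitive graph]
{The two largest components of percolation on a finite transitive graph}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider percolation on an arbitrary transitive graph with $n$ vertices, assuming neither the triangle condition nor anything about the degree or the geometry. Let $M$ be the expected size of the largest component. We prove that if $M\le cn$, then the second largest component has expected size at least $c\min\{M,(n/M)^2\}$. Thus the Erd\H{o}s--R\'enyi scale $n^{2/3}$ is extremal: a unique giant component always has many more than $n^{2/3}$ vertices. We also prove that once $M$ is of order $\sqrt{n\chi}$, where $\chi$ is the susceptibility, it stays so at all larger $p$, up to a logarithm. Finally, we show that the volume growth bound of Kozma and Nachmias holds without the triangle condition when paths are given a suitable length.
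\end{abstract}

\maketitle

\section{{\bf Introduction}}

Let $G=(V,E)$ be a transitive graph on $n$ vertices, one of which is called $0$. Under $\PP_p$ the edges are \emph{open} independently with probability $p$. We write $x\lr y$ when an open path joins $x$ to $y$, and $\C(x)$ for the component of $x$. The components, listed by decreasing size, are $\C_1,\C_2,\dots$, and the list is continued by empty sets. Put
\[
M(p)=\E_p|\C_1|,\qquad \chi(p)=\E_p|\C(0)| .
\]
On the complete graph the largest component separates from the others when its size passes $n^{2/3}$. Borgs, Chayes, van der Hofstad, Slade and Spencer \cite{BCHSS} found critical components of this size on all graphs satisfying their finite triangle condition, and Kozma and Nachmias \cite{KN2} described the geometry of these components. We ask what can be said about the transition when transitivity is the only hypothesis. Throughout, $c$ and $C$ denote positive \emph{universal} constants.

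\begin{theorem}\label{second}
There is $c>0$ such that for every finite transitive graph and every $p$ with $M(p)\le cn$,
\begin{equation}\label{duality}
\E_p|\C_2|\ \ge\ c\,\min\Big\{M(p),\ \Big(\frac{n}{M(p)}\Big)^{2}\Big\}.
\end{equation}
In particular:
\begin{enumerate}
\item along any sequence of transitive graphs and parameters with $n\to\infty$ and $\E|\C_2|=o(\E|\C_1|)$, we have $n^{-2/3}\,\E|\C_1|\to\infty$;
\item if $G$ is connected and $n\ge2$, then $\max_p\E_p|\C_2|\ge cn^{2/3}$.
\end{enumerate}
\end{theorem}

Our second result compares different values of $p$. Since $\E_p\sum_i|\C_i|^2=n\chi(p)$, the ratio
\[
\rho(p)=\frac{M(p)}{\sqrt{n\chi(p)}}
\]
lies in $(0,1]$. It is of order one when $\C_1$ accounts for a positive fraction of the connected pairs of vertices.

\begin{theorem}\label{mono}
There is $c>0$ such that for every finite transitive graph and all $p\le q$,
\[
\rho(q)\ \ge\ \frac{c\,\rho(p)^4}{\log\big(2\chi(q)/\chi(p)\big)} .
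\]
\end{theorem}

\noindent{\bf Remark.} On the complete graph \eqref{duality} is sharp up to the constant below and inside the critical window. At $p=(1+\epsilon)/n$ with $n^{-1/3}\ll\epsilon\ll1$ the two largest components have sizes of order $\epsilon n$ and $\epsilon^{-2}\log(\epsilon^3n)$, see \cite{Bo,L}, so there \eqref{duality} misses only the logarithm. The scale $n^{2/3}$ in (1) and (2) cannot be improved.

\subsection{Discussion}
In \cite{BCHSS} the critical probability of a finite transitive graph is defined by $\chi(p_c)=\lambda n^{1/3}$. This definition is intended for mean-field graphs, and the problem of finding a general one is raised in \cite{BCHSS,NP,KN2}. The function $\rho$ offers a definition which involves no exponent. On a connected graph it moves continuously from $\rho(0)=n^{-1/2}$ to $\rho(1)=1$. Also
\[
1-\rho^2=\frac{\operatorname{Var}|\C_1|+\E\sum_{i\ge2}|\C_i|^2}{n\chi},
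\]
so $\rho\to1$ says that there is one giant component and that its size is concentrated. For fixed $\lambda\in(0,1)$ let $p_c$ be the least $p$ with $\rho(p)\ge\lambda$. In the scaling window of \cite{BCHSS} one has $M\asymp n^{2/3}$ and $\chi\asymp n^{1/3}$, so $\rho\asymp1$ there.

The difficulty with such a definition is that $\rho$ is a ratio of two increasing functions. A priori, the component which dominates at $p_c$ could later be overtaken by a crowd of others. Theorem \ref{mono} excludes this up to a logarithm: for all $p\ge p_c$,
\[
\frac{c\lambda^4\sqrt{n\chi(p)}}{\log(2\chi(p)/\chi(p_c))}\ \le\ M(p)\ \le\ \sqrt{n\chi(p)} .
\]
In particular, above $p_c$ the ratio $M(p)/M(p_c)$ is bounded if and only if $\chi(p)/\chi(p_c)$ is bounded. The two usual ways of locating the upper end of the scaling window therefore agree on every transitive graph.

These results fall short of a complete description of the window. We have not been able to remove the logarithm from Theorem \ref{mono}. Nor do we prove that the two largest components are comparable whenever $\rho$ is small, which would identify the transition in Theorem \ref{second} with the one in Theorem \ref{mono}.

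\subsection{The natural length of a path}
The main estimate of \cite{KN2} is that, under the triangle condition, the critical ball of radius $r$ in the intrinsic metric has expected volume $O(r)$. Such a bound is not expected in low dimensions, so we change the length. For $A\subset V$ let
\[
U_p(z,A)=\PP_p(z\lr A),\qquad \|A\|_p=\Big(\sum_{z\in V}U_p(z,A)^2\Big)^{1/2}.
\]
These are deterministic functions of $A$, which we shall also evaluate at random sets. Paths are identified with their vertex sets in this notation. Observe that $\|A\|_p$ is increasing in $A$ and that $\|A\cup A'\|_p\le\|A\|_p+\|A'\|_p$. We call $\|\gamma\|_p^2$ the \emph{natural length} of the path $\gamma$; it is at least the number of vertices of $\gamma$. Set
\[
B_p(x,r)=\{y:\text{ some open path $\gamma$ from $x$ to $y$ has }\|\gamma\|_p^2\le r\}.
\]

\begin{theorem}\label{growth}
For every finite transitive graph, every $p$ and all $r,t>0$,
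\begin{enumerate}
\item \quad $\E_p|B_p(0,r)|\le16r$,
\item \quad $\E_p\big|\C(0)\setminus B_p(0,t\chi(p))\big|\le 8\cdot2^{-\sqrt t/18}\,\chi(p)$.
\end{enumerate}
\end{theorem}

Thus two typical connected vertices are always at natural distance of order $\chi$. Besides the Harris and BK inequalities, the proofs use two known results. The first is stated in \cite{H} with a quantile of $|\C_1|$ in place of the mean; it implies that the two are comparable.

\begin{theorem}[Theorem 2.2 of \cite{H}]\label{tight}
On every finite graph, for all $p$ and $t>0$,
\[
\PP_p\big(|\C_1|\le tM(p)\big)\le Ct,\qquad \PP_p\big(|\C_1|\ge tM(p)\big)\le Ce^{-ct}.
\]
\end{theorem}

\begin{theorem}[van den Berg, H\"aggstr\"om and Kahn \cite{BHK}]\label{bhk}
Consider independent percolation, with arbitrary edge probabilities, on a finite graph with distinct vertices $s,s'$. Given $s\nlr s'$, an increasing function of the set of open edges in the component of $s$ and an increasing function of the set of open edges in the component of $s'$ have nonpositive covariance.
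\end{theorem}

\subsection{Related work}
The near-critical behaviour of the largest components has been studied under mean-field hypotheses in \cite{BCHSS,N,KN2,HN}. For arbitrary finite transitive graphs, Easo and Hutchcroft \cite{EH} and Easo \cite{E} treat the uniqueness of, and the threshold for, components of \emph{linear} size. Our results concern the sublinear sizes at which the giant component is formed.

Several ideas below are borrowed. The recursion which proves Theorem \ref{growth}(1) is that of Kozma and Nachmias \cite{KN1,KN2}. They feed it with a reverse BK inequality derived from the triangle condition, and our replacement, Lemma \ref{glue}, needs no such condition. See \cite{PS} for another reverse inequality in high dimensions. Lemma \ref{tilt} is not new: an inequality of this form, with the same weight and exponent, is Proposition 1 of \cite{Poly}, and it is applied conditionally on a random path in \cite[Lemma 2.1]{QM}. We give a proof of the version we need. Our random path is modelled on the backbone of a random current \cite{A}. The splitting of an explored path among conditionally independent copies is due to Gladkov \cite{G}. The use of exploration martingales in the study of uniqueness goes back to \cite{AKN}.

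\section{Proofs}

The theorems rest on two lemmas. In the first, edges are independent and may have different probabilities. An \emph{exploration} examines distinct edges one at a time; the choice of the next edge, and the decision to stop, depend only on the states seen so far.

\begin{lemma}\label{glue}
Let $X,Y$ be increasing events, and fix an exploration which determines whether $X$ occurs. Let $g_1,g_2,\dots$ be sets of edges, let $Z_j$ be the event that $g_j$ is the first of them to be entirely open, and let $Z=\bigcup_jZ_j$. Suppose that on $Y\setminus Z$ the event $X$ fails, and $Y$ still holds after all the examined edges are closed. Then
\[
\PP(X)\PP(Y)\le\sum_j\PP(X\mid g_j\text{ is open})\,\PP(Y\cap Z_j).
\]
\end{lemma}

To handle $p\le q$ together, we replace each edge of $G$ by a \emph{primary} edge, open with probability $p$, and a parallel \emph{secondary} edge, open with probability $(q-p)/(1-p)$ (or $0$ if $p=1$). The symbols $\lr_p$ and $\C_p(x)$ refer to primary edges, and $\lr_q$ and $\C_q(x)$ to all edges. A \emph{trail} is a walk which repeats no edge.

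\begin{lemma}\label{trail}
On the event $a\lr_pb$ one can choose an open primary trail $\Gamma_{ab}$ from $a$ to $b$, and a random variable $R_{ab}$ which determines it, such that
\begin{enumerate}
\item for every $z\in V$,
\[
\PP(z\lr_q\Gamma_{ab}\mid R_{ab})\ge\tfrac13\,U_q(z,\Gamma_{ab});
\]
\item for every integer $k\ge0$,
\[
\sum_{b\in V}\PP\Big(a\lr_pb,\ \|\Gamma_{ab}\|_q\ge18k\sqrt{\chi(q)}\Big)\le2^{2-k}\chi(q).
\]
\end{enumerate}
The choice uses only the primary edges and independent randomness. It does not depend on $q$, and its law is equivariant under the automorphisms of $G$.
\end{lemma}

We deduce the three theorems before proving the lemmas.

\medskip
\noindent{\bf Proof of Theorem \ref{growth}.}
A trail contains a path with the same endpoints, so part (2) is Lemma \ref{trail}(2) with $q=p$ and $k=\lfloor\sqrt t/18\rfloor$.

For part (1) fix $a,b,z$ and apply Lemma \ref{glue} with
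\[
X=\{z\in B_p(a,r)\},\qquad Y=\{z\in B_p(b,r)\},
\]
where the $g_j$ are the paths from $a$ to $b$ of natural length at most $4r$. The exploration keeps examining edges with an endpoint already known to lie in $B_p(a,r)$. Passing to a subpath does not increase the natural length, so this finds all of $B_p(a,r)$. Off $Z$ the two balls are disjoint, by the subadditivity of $\|\cdot\|_p$, and the hypothesis of the lemma follows.

We have $\PP(X\mid g_j\text{ is open})\le U_p(z,g_j)$. Given that $g_j$ is open, $Z_j$ is a decreasing event, so Harris' inequality gives $\PP(Y\cap Z_j)\le U_p(z,g_j)\PP(Z_j)$. Write $v(r)=\E|B_p(0,r)|$. Summing over $z$ and then over $b$ yields
\[
v(r)^2\le4r\,v(4r).
\]
Hence $w(r)=v(r)/(16r)$ satisfies $w(4r)\ge w(r)^2$. As $v\le n$, we have $w(4^kr)\to0$, and so $w(r)\le1$. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{mono}.}
Write $M,\rho,\chi$ for the values at $p$, and $\chi'=\chi(q)$. Let $k$ and $k'$ be the least integers such that $2^{2-k}\chi$ and $2^{2-k'}\chi'$ are at most $\rho^2\chi/16$. Call a path $\gamma$ \emph{short} if $\|\gamma\|_q\le54\sqrt{\chi'}$. Call it \emph{good} if it is primary and
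\[
\|\gamma\|_p\le18k\sqrt\chi,\qquad\|\gamma\|_q\le18k'\sqrt{\chi'} .
\]
Let $A(x)$ and $B(x)$ be the sets of vertices joined to $x$ by open short paths and by open good paths, respectively. Lemma \ref{trail}(2) for the pair $(q,q)$ gives
\begin{equation}\label{sizeA}
\E|A(x)|\ge\chi'/2 .
\end{equation}
For the pairs $(p,p)$ and $(p,q)$, which use the same trail, it gives $\E|\C_p(x)\setminus B(x)|\le M^2/(8n)$. On the event $|\C_p(x)|\ge M/2$ we have
\[
|B(x)|^2\ge\frac M4\Big(|\C_p(x)|-2|\C_p(x)\setminus B(x)|\Big),
\]
because the right side is negative unless $|B(x)|\ge|\C_p(x)|/2$. By transitivity, $\E[|\C_p(x)|;\,|\C_p(x)|\ge M/2]\ge(\E_p|\C_1|^2-M^2/4)/n\ge3M^2/(4n)$. Therefore
\begin{equation}\label{sizeB}
\E|B(x)|^2\ge M^3/(8n).
\end{equation}

Fix $a,b,b',z$ and apply Lemma \ref{glue} with
\[
X=\{z\in A(a)\},\qquad Y=\{b',z\in B(b)\},
\]
exploring $A(a)$ as in the previous proof. The $g_j$ are the unions $S\cup T\cup T'$, where $S$ is a short path from $a$, $T$ is a good path from $b$ to the last vertex of $S$, and $T'$ is a good path from $b$ to $b'$. We list them in nondecreasing order of the number of edges of $S$. Then
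\[
Z=\{b'\in B(b),\ A(a)\cap B(b)\ne\emptyset\},
\]
and the hypothesis of the lemma holds. Clearly $\PP(X\mid g_j\text{ is open})\le U_q(z,g_j)$.

On $Z_j$ only the last vertex of $S$ belongs to $B(b)$, for otherwise an earlier member of the list would be open. Thus no open good path from $b$ uses an edge of $S$. On $Y\cap Z_j$ the vertex $z$ is therefore joined to $T\cup T'$ by open primary edges outside $g_j$, and Harris' inequality gives $\PP(Y\cap Z_j)\le U_p(z,T\cup T')\PP(Z_j)$. By Cauchy--Schwarz,
\[
\sum_zU_q(z,g_j)U_p(z,T\cup T')\le\|g_j\|_q\|T\cup T'\|_p\le Ckk'\sqrt{\chi\chi'} .
\]
We sum the conclusion of the lemma over $z,a,b'$. Since $z\in A(a)$ if and only if $a\in A(z)$, the bounds \eqref{sizeA} and \eqref{sizeB} give
\begin{equation}\label{glued}
\frac{\chi'M^3}{16n}\le Ckk'\sqrt{\chi\chi'}\;\E\big[|\C_p(b)|\,|\C_q(b)|\big].
\end{equation}

Let $\Sigma$ be the sum of the squared sizes of the primary components. Any four vertices of a tree can be paired by two edge-disjoint paths, so the BK inequality gives $\E\Sigma^2\le3(n\chi)^2$. Averaging over $b$ and using Cauchy--Schwarz and Theorem \ref{tight},
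\[
\E\big[|\C_p(b)|\,|\C_q(b)|\big]\le\frac1n(\E\Sigma^2)^{1/2}(\E_q|\C_1|^2)^{1/2}\le C\chi M(q).
\]
With $M^2=\rho^2n\chi$, inequality \eqref{glued} becomes $\rho(q)\ge c\rho^3/(kk')$. Finally, $kk'\le C\log^2(2/\rho)\log(2\chi'/\chi)\le C\rho^{-1}\log(2\chi'/\chi)$. \qed

\medskip
\noindent{\bf Proof of Theorem \ref{second}.}
The plan is as follows. If $\C_1$ is much larger than $\C_2$, then deleting $\C_1$ shatters the largest component of an independent configuration. This gives a test for being the largest component on which a single edge has little effect. An exploration then needs a long time to settle the test, and it often ends with a negative answer.

Write $M=M(p)$ and $\theta=M/n$. Let $W_m$ be the number of vertices in components of size at least $m$. The BK inequality for pairs of vertices in distinct components, followed by Cauchy--Schwarz and Theorem \ref{tight}, gives
\[
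\E W_m^2\le(\E W_m)^2+\E[|\C_1|W_m]\le(\E W_m)^2+CM(\E W_m^2)^{1/2}.
\]
Hence
\begin{equation}\label{mom}
(\E W_m^2)^{1/2}\le\E W_m+CM,\qquad\operatorname{Var}W_m\le CM(\E W_m+CM).
\end{equation}
If $\E W_m/M$ exceeds a large constant, the inequalities of Chebyshev and Markov show that $W_m>|\C_1|$, and so $|\C_2|\ge m$, with probability at least $1/2$. Thus there is a universal $K$ such that
\begin{equation}\label{few}
\PP(|\C_2|\ge m)<1/2\quad\Longrightarrow\quad(\E W_m^2)^{1/2}\le KM .
\end{equation}

Using Theorem \ref{tight} we choose universal constants in the following order. Take $\epsilon\in(0,1/2)$ so small that every event of probability at most $3\epsilon$ contributes at most $M/4$ to $\E|\C_1|$. Take $\epsilon_1>0$ with $\PP(|\C_1|<\epsilon_1M)\le\epsilon$, and put $\kappa=\epsilon\epsilon_1/K$. Take $\epsilon_2\in(0,\epsilon_1]$ with $\PP(|\C_1|<2\epsilon_2M)\le\kappa/2$, and put $m=\epsilon_2M$. If $\PP(|\C_2|\ge m)>\epsilon$, then \eqref{duality} holds. We assume the opposite, so that \eqref{few} applies, and prove that $\E|\C_2|\ge c\theta^{-2}$.

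\smallskip
\noindent\emph{The test.} For $A\subset V$ define
\[
\varphi(A)=\frac1{M^2}\sum_{a,b}\PP\big(a\lr b,\ |\C(a)|\ge m,\ \Gamma_{ab}\cap A\ne\emptyset\big).
\]
This function is increasing, subadditive and invariant under automorphisms. Let $f(A)$ be the probability that all components of percolation on $G\setminus A$ have fewer than $m$ vertices. If $f(A)>\kappa$, then with probability at least $\kappa/2$ this event occurs together with $|\C_1|\ge2m$. In that case at least $2m^2$ ordered pairs in $\C_1$ are connected only through $A$. So
\[
f(A)>\kappa\quad\Longrightarrow\quad\varphi(A)\ge\alpha:=\kappa\epsilon_2^2 .
\]
Conditioning on the vertex set of $\C_1$ shows that
\begin{multline*}
\PP\big(|\C_1|\ge\epsilon_1M,\ |\C_2|<m,\ f(\C_1)\le\kappa\big)\\
=\sum_{|A|\ge\epsilon_1M,\ f(A)\le\kappa}\PP(A\text{ is a component})f(A)\le\frac{\kappa\,\E W_m}{\epsilon_1M}\le\epsilon .
\end{multline*}
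It follows that $\PP(\varphi(\C_1)<\alpha)\le3\epsilon$. If $x$ is an independent uniform vertex, the choice of $\epsilon$ gives
\begin{equation}\label{test}
\PP\big(x\in\C_1,\ \varphi(\C_1)<\alpha\big)\le\theta/4,\qquad\PP\big(\varphi(\C(x))\ge\alpha\big)\ge3\theta/4 .
\end{equation}

The number $h=\E\varphi(\C(z))$ does not depend on $z$. Averaging over $z$,
\[
h=\frac1{nM^2}\sum_{a,b}\E\Big[\one_{\{a\lr b,\ |\C(a)|\ge m\}}\sum_zU_p(z,\Gamma_{ab})\Big].
\]
By Lemma \ref{trail}(1) with $q=p$, the inner sum is at most
\[
3\,\E\big[|\C(a)|\bigm|R_{ab}\big]\le3m+3\,\E\big[|\C(a)|\one_{\{|\C(a)|\ge m\}}\bigm|R_{ab}\big].
\]
Using Cauchy--Schwarz, \eqref{few} and Theorem \ref{tight} we obtain
\begin{equation}\label{hsmall}
h\le\frac6{nM^2}\,\E\sum_{i:|\C_i|\ge m}|\C_i|^3\le\frac6{nM^2}\,\E\big[|\C_1|^2W_m\big]\le C\theta .
\end{equation}
We take the constant in the hypothesis $\theta\le c$ so small that $h\le\alpha/24$.

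\smallskip
\noindent\emph{The exploration.} Discover $\C(x)$ by examining, one at a time, edges leading from the vertices found so far to new vertices. Let $Y_t$ be the conditional expectation of $\varphi(\C(x))$ after $t$ steps. This is a nonnegative martingale with $Y_0=h$ and $Y_\infty=\varphi(\C(x))$. Opening the edge examined at step $t$ adds to $\C(x)$ at most the component of its new endpoint among the undiscovered vertices. Since $\varphi$ is increasing and subadditive,
\begin{equation}\label{incr}
Y_t-Y_{t-1}=\big(\one_{\{\text{the edge is open}\}}-p\big)D_t,\qquad0\le D_t\le h,
\end{equation}
where $D_t$ is determined by the first $t-1$ steps.

Let $\sigma$ and $\sigma'$ be the first times at which $Y_t\ge\alpha/8$ and $Y_t\ge\alpha/4$. When they are finite, $Y_\sigma\le\alpha/6$ and $Y_{\sigma'}\le\alpha/3$. By Markov's inequality $\PP(Y_\infty\ge\alpha)\le\frac13\PP(\sigma'<\infty)$, so \eqref{test} yields
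\begin{equation}\label{fail}
\PP(\sigma'<\infty,\ Y_\infty<\alpha)\ge2\,\PP(Y_\infty\ge\alpha)\ge3\theta/2 .
\end{equation}

Now run the martingale from time $\sigma$ until $\ell$ more open edges are found or the exploration ends. The expected number of steps, multiplied by $p$, is at most $\ell$. By \eqref{incr}, the stopped martingale has conditional variance at most $h^2\ell$. If $\sigma'<\infty$ and $|\C(x)|\le\ell$, it must rise by at least $\alpha/12$. As $\PP(\sigma<\infty)\le8h/\alpha$, Kolmogorov's maximal inequality gives
\[
\PP(\sigma'<\infty,\ |\C(x)|\le\ell)\le\frac{8h}\alpha\cdot\frac{144h^2\ell}{\alpha^2}.
\]
By \eqref{hsmall} this is at most $\theta/4$ for $\ell=\lfloor c\theta^{-2}\rfloor$ with $c$ small. Subtracting it and the first bound in \eqref{test} from \eqref{fail}, we find that
\[
\PP(x\notin\C_1,\ |\C(x)|>\ell)\ge\theta .
\]

In other words, $W'=\sum_{i\ge2}|\C_i|\one_{\{|\C_i|>\ell\}}$ has mean at least $M$. Since $W'\le W_{\ell+1}\le W'+|\C_1|$, the bound \eqref{mom} gives $\E W'^2\le C(\E W')^2$. Hence $\PP(|\C_2|>\ell)=\PP(W'>0)\ge c$, which proves \eqref{duality}.

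Assertion (1) follows at once. For (2), the function $M$ increases continuously from $1$ to $n$, so we may choose $p$ with $M(p)=n^{2/3}$. If $n^{2/3}>cn$, then $n$ is bounded and we take $p=0$ instead. \qed

\medskip
It remains to prove the two lemmas.

\medskip
\noindent{\bf Proof of Lemma \ref{glue}.}
Let $\omega$ be the configuration and $e_1,\dots,e_\tau$ the examined edges. Let $x_t$ be the conditional probability of $X$ after $t$ steps. Let $y_t$ be the indicator that $\omega$ belongs to $Y$ after $e_1,\dots,e_t$ are closed; it is nonincreasing in $t$. Summation by parts gives
\begin{equation}\label{parts}
Q:=x_\tau y_\tau+\sum_{t=1}^\tau x_{t-1}(y_{t-1}-y_t)=x_0y_0+\sum_{t=1}^\tau y_t(x_t-x_{t-1}).
\end{equation}
For an edge $e$ of probability $p_e$ we can write
\begin{equation}\label{term}
\one_{\{t\le\tau,\ e_t=e\}}\,y_t(x_t-x_{t-1})=(\omega(e)-p_e)H_{t,e},
\end{equation}
where $H_{t,e}$ does not depend on $\omega(e)$. Moreover $H_{t,e}\ge0$, since $X$ is increasing. So the last sum in \eqref{parts} has mean zero, and $\E Q=\PP(X)\PP(Y)$. The hypothesis implies that $Q=0$ off $Z$.

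Fix $j$. Let $\tilde x_t\ge x_t$ be the conditional probability, after $t$ steps, that $\omega\cup g_j\in X$. Define $\tilde Q\ge Q$ by \eqref{parts} with $\tilde x$ in place of $x$. The representation \eqref{term} holds for $\tilde x$ too, now with $H_{t,e}=0$ for $e\in g_j$. For $e\notin g_j$ the indicator of $Z_j$ is nonincreasing in $\omega(e)$. Conditioning on all other edges, we get $\E[\one_{Z_j}(\omega(e)-p_e)H_{t,e}]\le0$. Therefore
\[
\E[Q\one_{Z_j}]\le\E[\tilde Q\one_{Z_j}]\le\tilde x_0\,\E[y_0\one_{Z_j}]=\PP(X\mid g_j\text{ is open})\,\PP(Y\cap Z_j).
\]
Now sum over $j$. \qed

\medskip
Conditioning on our trail will produce the following measure. Consider independent percolation $\PP$ on a finite multigraph, with arbitrary edge probabilities, and a set $S$ of vertices. Let $N$ be the number of components meeting $S$, and let $\Ph$ be the probability measure with density proportional to $2^N$ with respect to $\PP$.

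\begin{lemma}[cf.\ \cite{Poly}]\label{tilt}
Every vertex $u$ satisfies $\Ph(u\nlr S)^3\le\PP(u\nlr S)$. Consequently $\Ph(u\lr S)\ge\frac13\PP(u\lr S)$.
\end{lemma}

\noindent{\bf Proof.}
We use induction on the number of edges. Loops may be discarded, and by continuity we may assume that all edge probabilities are less than $1$. The claim is trivial if $u\in S$ or if $u$ is isolated. Otherwise choose an edge $e=uv$ and regard its probability $s\in[0,1]$ as a variable. The claim holds at $s=0$ and $s=1$, by induction applied to the graphs with $e$ deleted and contracted. As $\PP(u\nlr S)$ is affine in $s$, it suffices to show that $\psi(s)=\Ph(u\nlr S)^3$ is convex.

Let $\Ph_0$ be the measure at $s=0$. Opening $e$ halves $2^N$ if $u$ and $v$ lie in distinct components meeting $S$, and leaves it unchanged otherwise. Hence
\[
\psi(s)=\psi(0)\Big(\frac{1-\alpha s}{1-\beta s}\Big)^3,
\]
where
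\[
\alpha=\Ph_0(v\lr S\mid u\nlr S),\qquad\beta=\tfrac12\,\Ph_0(u\lr S,\ v\lr S,\ u\nlr v).
\]
We claim that $\beta\le\alpha/2$. Granting this, $A=\alpha/(1-\alpha s)$ and $B=\beta/(1-\beta s)$ satisfy $A\ge2B\ge0$ on $[0,1)$, and $\psi''=6(A-B)(A-2B)\psi\ge0$, as required.

To prove the claim, sample $\Ph_0$ and colour each component meeting $S$ red or blue by an independent fair coin. This coloured measure has another description. Add a red and a blue vertex, join each to every vertex of $S$ by an edge of probability $1-\delta$, condition the two new vertices not to be connected, and let $\delta\to0$. Before taking the limit, apply Theorem \ref{bhk} with $s'$ the blue vertex and with $u$ and the red vertex merged into the other source. The event that $u$ is joined to the red vertex in the unmerged graph is an increasing function of the open edges in the component of this source. We conclude that, given that $u$ is not blue, the events $\{u\text{ red}\}$ and $\{v\text{ blue}\}$ are negatively correlated. Equivalently,
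\[
\Ph_0(u\text{ red},\ v\text{ blue})\le\Ph_0(u\text{ red})\,\Ph_0(v\text{ blue}\mid u\nlr S).
\]
The left side is $\beta/2$, and the right side is at most $\frac12\cdot\frac\alpha2$. \qed

\medskip
\noindent{\bf Proof of Lemma \ref{trail}.}
Let $\omega$ be the set of open primary edges, and order the primary edges uniformly at random. We define a recursive search from a vertex $v$, called the \emph{tip}, with a set $F$ of used edges. It succeeds if $v=b$. If $v\ne b$ and all primary edges at $v$ are in $F$, it fails. Otherwise let $e=vw$ be the first primary edge at $v$ outside $F$. There are two options:
\begin{itemize}
\item \emph{skip}: search from $(v,F\cup\{e\})$, without examining $e$;
\item \emph{cross}: examine $e$; fail if it is closed, and otherwise search from $(w,F\cup\{e\})$.
\end{itemize}
A fresh fair coin decides which option is tried first, and the other is tried only if the first fails. By induction, the search from $(v,F)$ succeeds exactly when $v$ is connected to $b$ in $\omega\setminus F$. Start from $(a,\emptyset)$. The record $R=R_{ab}$ consists of the order of the edges and the sequence of options along the successful branch. The edges crossed on that branch form the trail $\Gamma=\Gamma_{ab}$.

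\smallskip
\noindent\emph{The law given the record.} Fix a possible record, with used edges $e_1,\dots,e_m$, and put $F_i=\{e_1,\dots,e_i\}$ and $F=F_m$. Suppose that its trail is open. Then at each step the recorded option can succeed. The other option can succeed as well exactly when $e_i$ is open and its endpoints are connected in $\omega\setminus F_i$. Call such steps \emph{free} and the others \emph{forced}. Given $\omega$ and the order, the record has probability $2^{-J}$, where $J$ is the number of free steps. Let $\mathsf k$ count components. Restoring $e_m,\dots,e_1$ one at a time shows that
\[
J=|\omega\cap F|-\mathsf k(\omega\setminus F)+\mathsf k(\omega).
\]

Form a graph $H$ by deleting the crossed edges, and by detaching each skipped edge from the tip at which it was skipped and attaching it to a new vertex of its own. Let $S$ consist of the vertices of $\Gamma$ and the new vertices, and let $N$ count the primary components of $H$ meeting $S$. There are $\mathsf k(\omega\setminus F)+|F\setminus\omega|$ primary components in $H$, and in $\omega$ the $N$ which meet $S$ become one. Hence $J=|F|+1-N$. Given $R$, the primary edges of $H$ therefore have the law $\Ph$, and the secondary edges are independent with their original law. Also, $z$ is connected to $\Gamma$ if and only if it is connected to $S$ in $H$.

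\smallskip
\noindent\emph{Proof of (1).} Test whether $z\lr_qS$ as follows, starting with $u=z$. If the primary component of $u$ meets $S$, stop and declare success. Otherwise reveal this component and the secondary edges touching it. Then let $u$ be an unrevealed vertex joined to the revealed set by an open secondary edge, if there is one, and repeat.

Consider a history $\eta$ with no success so far, with revealed vertex set $A$. Then $A$ is a union of primary components and avoids $S$, so
\[
\Ph(\eta)=\PP(\eta)\,\frac{\E_{H\setminus A}2^N}{\E_H2^N}\ge\PP(\eta),
\]
since deleting vertices outside $S$ cannot decrease $N$. Given $\eta$, the two measures restrict to the corresponding measures on $H\setminus A$. By Lemma \ref{tilt}, success at the next step is at least one third as likely under $\Ph$ as under $\PP$. Summing over $\eta$ proves (1).

\smallskip
\noindent\emph{Proof of (2).} Let $\F$ be generated by the order, the coins and the states of all edges examined by the search, including those on failed branches. Given $\F$, the unexamined edges are independent with their original law. Let $v_0,\dots,v_L$ be the successive vertices of $\Gamma$. For an interval $I\subset\{0,\dots,L\}$ let $\xi_I(z)$ be the conditional probability, given $\F$, that $z$ is joined to $\{v_j:j\in I\}$ by unexamined open edges of either kind. Write $\xi=\xi_{\{0,\dots,L\}}$. We first show that
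\begin{equation}\label{sixth}
\E[\xi(z)\mid R]\ge\tfrac16\,U_q(z,\Gamma).
\end{equation}

Condition on all edges and on $R$. The coins at forced steps are still fair. For a forced step $i$ with $e_i$ open, let $K_i$ be the component in $\omega\setminus F_i$ of the tip of the losing option. All later tips lie in the component of $b$ in $\omega\setminus F_i$, so the $K_i$ are disjoint components of $\omega\setminus F$. An open edge off the trail can be examined only if, for some such $i$, it is $e_i$ or an edge of $K_i$, and the losing option at step $i$ is tried first.

Suppose that $z\lr_q\Gamma$, and follow an open path from $z$ until it first meets $\Gamma\cup\bigcup_iK_i$. None of its edges is examined. If it ends in $K_i\setminus\Gamma$, it can be continued to $\Gamma$ using edges of $K_i$ and, if $e_i$ was skipped, the edge $e_i$. With probability at least $1/2$ these are unexamined too. Together with (1), this proves \eqref{sixth}.

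Write $\chi=\chi(q)$, and let $|\cdot|_2$ be the norm of $\ell^2(V)$. The quantity $|\xi_I|_2$ is subadditive in $I$ and is at most $\sqrt\chi$ when $I$ is a singleton. For $k\ge1$ let
\[
E_k=\{a\lr_pb,\ |\xi|_2\ge3k\sqrt\chi\}.
\]
On $E_k$ a greedy choice gives $\F$-measurable disjoint intervals $I_1<\dots<I_k$ with $|\xi_{I_i}|_2\ge2\sqrt\chi$. We claim that for all $z_1,\dots,z_k$, with $z_0=a$ and $z_{k+1}=b$,
\begin{equation}\label{chain}
\E\Big[\one_{E_k}\prod_{i=1}^k\xi_{I_i}(z_i)^2\Big]\le2^k\prod_{i=0}^k\PP_q(z_i\lr z_{i+1}).
\end{equation}

Fix the order and the coins. After $t$ distinct edges have been examined, sample the other edges independently in $k+1$ copies, numbered $0,\dots,k$. Let $\Phi_t$ be the conditional probability that the examined open edges can be distributed among the copies, each edge to one copy only, so that $z_i\lr z_{i+1}$ in copy $i$ for every $i$. Then $\Phi_0$ is the product on the right of \eqref{chain}.

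Furthermore, $\Phi_t$ is a supermartingale. To see this, let $e$ be the next edge examined and condition on all other unexamined edges in all copies. If the event holds without $e$, both probabilities are $1$. Otherwise, once $e$ is examined the event has probability $p$ if giving $e$ to some single copy suffices, and $0$ if not. In the former case it had probability at least $p$ before $e$ was examined.

At the end of the search, on $E_k$, consider the event that there are $j_i\le j_i'$ in $I_i$ such that unexamined edges join $z_i$ to $v_{j_i}$ in copy $i-1$, and $z_i$ to $v_{j'_i}$ in copy $i$. By the symmetry between the two copies, it has conditional probability at least $\xi_{I_i}(z_i)^2/2$. These $k$ events are increasing, so by Harris' inequality they occur together with conditional probability at least $2^{-k}\prod_i\xi_{I_i}(z_i)^2$. When they do, we give copy $i$ the part of $\Gamma$ between the indices $j'_i$ and $j_{i+1}$, where $j'_0=0$ and $j_{k+1}=L$. These parts are edge-disjoint, so this is a distribution of the required kind. This proves \eqref{chain}.

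Summing \eqref{chain} over $z_1,\dots,z_k,b$ gives $(4\chi)^k\sum_b\PP(E_k)\le2^k\chi^{k+1}$. Thus $\zeta=|\xi|_2/(3\sqrt\chi)$ satisfies
\[
\sum_b\PP(a\lr_pb,\ \zeta\ge k)\le2^{-k}\chi
\]
for all integers $k\ge0$, the case $k=0$ being trivial. By \eqref{sixth} and the triangle inequality in $\ell^2(V)$, we have $\|\Gamma\|_q\le18\sqrt\chi\,\E[\zeta\mid R]$. So $\|\Gamma\|_q\ge18k\sqrt\chi$ implies $\E[(\zeta-k+1)_+\mid R]\ge1$. For $k\ge1$ the sum in (2) is therefore at most
\[
\sum_b\E\big[(\zeta-k+1)_+;\ a\lr_pb\big]\le\sum_{i\ge k-1}2^{-i}\chi=2^{2-k}\chi ,
\]
and for $k=0$ there is nothing to prove. \qed

\begin{thebibliography}{99}

\bibitem{A} M. Aizenman, Geometric analysis of $\varphi^4$ fields and Ising models, \emph{Comm. Math. Phys.} 86 (1982), 1--48.

\bibitem{AKN} M. Aizenman, H. Kesten and C. M. Newman, Uniqueness of the infinite cluster and continuity of connectivity functions for short and long range percolation, \emph{Comm. Math. Phys.} 111 (1987), 505--531.

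\bibitem{BHK} J. van den Berg, O. H\"aggstr\"om and J. Kahn, Some conditional correlation inequalities for percolation and related processes, \emph{Random Structures Algorithms} 29 (2006), 417--435.

\bibitem{Bo} B. Bollob\'as, The evolution of random graphs, \emph{Trans. Amer. Math. Soc.} 286 (1984), 257--274.

\bibitem{BCHSS} C. Borgs, J. T. Chayes, R. van der Hofstad, G. Slade and J. Spencer, Random subgraphs of finite graphs: I. The scaling window under the triangle condition, \emph{Random Structures Algorithms} 27 (2005), 137--184.

\bibitem{E} P. Easo, Existence of a percolation threshold on finite transitive graphs, arXiv:2208.09501.

\bibitem{EH} P. Easo and T. Hutchcroft, Supercritical percolation on finite transitive graphs I: Uniqueness of the giant component, \emph{Duke Math. J.} 173 (2024).

\bibitem{G} N. Gladkov, Percolation inequalities and decision trees, arXiv:2408.08457.

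\bibitem{HN} R. van der Hofstad and A. Nachmias, Hypercube percolation, \emph{J. Eur. Math. Soc.} 19 (2017), 725--814.

\bibitem{H} T. Hutchcroft, Power-law bounds for critical long-range percolation below the upper-critical dimension, \emph{Probab. Theory Related Fields} 181 (2021), 533--570.

\bibitem{KN1} G. Kozma and A. Nachmias, The Alexander--Orbach conjecture holds in high dimensions, \emph{Invent. Math.} 178 (2009), 635--654.

\bibitem{KN2} G. Kozma and A. Nachmias, A note about critical percolation on finite graphs, arXiv:0909.4351.

\bibitem{L} T. {\L}uczak, Component behavior near the critical point of the random graph process, \emph{Random Structures Algorithms} 1 (1990), 287--310.

\bibitem{N} A. Nachmias, Mean-field conditions for percolation on finite graphs, \emph{Geom. Funct. Anal.} 19 (2009), 1171--1194.

\bibitem{NP} A. Nachmias and Y. Peres, Critical random graphs: diameter and mixing time, \emph{Ann. Probab.} 36 (2008), 1267--1286.

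\bibitem{PS} R. Panis and B. Schapira, On reversing the Simon--Lieb inequality in high-dimensional percolation, arXiv:2605.30299.

\bibitem{Poly} \emph{Polynomial decay of the one-arm probability for critical percolation in dimensions three and higher}, preprint, arXiv:2612.24674.

\bibitem{QM} \emph{Quasi-multiplicativity and scaling relations in three-dimensional critical percolation}, preprint, arXiv:2612.50439.

\end{thebibliography}
\end{document}
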